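# Which truncated Brown–Peterson spectra are commutative?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $BP\langle n\rangle$ has an $E_\infty$ form at the prime $p$ if and only if $n\le 2$ or $(p,n)=(2,3)$. In all other cases, and for $BP$ itself, there is not even an $H_\infty$ ring structure.

## 1. Introduction

A *form of* $BP\langle n\rangle$ is a homotopy commutative ring spectrum $R$ with a ring map $BP\to R$ such that $\mathbb Z_{(p)}[v_1,\dots,v_n]\to\pi_*R$ is an isomorphism. We allow $n=\infty$, which gives $BP$. All forms have the same $p$-completion as spectra [AL].

May asked whether $BP$ is an $E_\infty$ ring. Johnson and Noel [JN] approached the question through power operations, and showed for $p\le13$ that Quillen's map $MU_{(p)}\to BP$ is not $H_\infty$. Senger [Se] extended this to all primes, and Sukarto [Su] proved their general conjecture on $p$-typical orientations. For the spectra themselves, the best previous results are the following.

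* $BP$ is $E_4$ [BM], and every $BP\langle n\rangle$ has an $E_3$ form [HW].
* $BP\langle 0\rangle$ and $BP\langle1\rangle$ have classical $E_\infty$ forms. So does $BP\langle2\rangle$ at $p=2$, by Lawson–Naumann [LN], and at $p=3$, by Hill–Lawson [HL]. These constructions use particular modular and Shimura curves.
* For $4\le n\le\infty$, $BP\langle n\rangle$ is not $E_{2(p^2+2)}$, by Lawson [La] and Senger [Se]. The proofs use secondary operations and do not exclude $H_\infty$ structures.

This left open $BP\langle2\rangle$ for $p\ge5$ and $BP\langle3\rangle$ at every prime; see [LN, §1] and [Se, §1.3]. We settle these cases, together with the $H_\infty$ version of May's question.

**Theorem A.** *Let $p$ be a prime and $0\le n\le\infty$. The following are equivalent.*

1. *Some form of $BP\langle n\rangle$ is an $E_\infty$ ring.*
2. *The spectrum $BP\langle n\rangle^\wedge_p$ admits an $H_\infty$ ring structure.*
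3. *Either $n\le2$, or $(p,n)=(2,3)$.*

In particular, $BP$ is not $H_\infty$ at any prime. Inverting $v_n$ gives $E_\infty$ forms of the uncompleted Johnson–Wilson spectra $E(2)$ at all primes and $E(3)$ at $p=2$.

Existence rests on closed formulas for power operations. We consider two cases:

* $n=2$, $p$ is any prime, and $\kappa=-p$;
* $n=3$, $p=2$, and $\kappa\in2\mathbb Z_2^\times$ is the root of $2\kappa^2+3\kappa+2=0$.

Let $\Gamma/\mathbb F_p$ be the reduction of the Lubin–Tate law with $[\kappa](x)=\kappa x+x^{p^n}$. Let
$$\widehat E=E(\mathbb F_{p^n},\Gamma)^{h(\mathbb F_{p^n}^\times\rtimes\mathrm{Gal})},$$
which is an $E_\infty$ ring by [GH].

**Theorem B.** *There are presentations*
$$\pi_*\widehat E=\mathbb Z_p[v_1,\dots,v_{n-1},v_n^{\pm1}]^\wedge,\qquad \widehat E^*(B\Sigma_p)/\mathrm{tr}=\big(\mathbb Z_p[y,z_0,\dots,z_{n-2},z_{n-1}^{\pm1}]/(yz_0-\kappa)\big)^\wedge,$$
*completed at the homogeneous maximal ideals, in which the total power operation on $v_i\in\widehat E^0(S^{2p^i-2})$ is $y^{p^i-1}v_i'$, with the following formulas. For $n=2$,*
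$$v_1=z_0+y^pz_1,\qquad v_2=z_1,\qquad v_1'=z_0^p+yz_1,\qquad v_2'=z_1^p.$$
*For $(p,n)=(2,3)$, with $\varepsilon=(1-\kappa)^2(1+2\kappa)$,*
$$\begin{aligned}
v_1&=z_0+y^2z_1,& v_1'&=z_0^2+yz_1,\\
v_2&=z_1+\kappa^2y^3z_1^2+y^4z_2,& v_2'&=z_1^2+\kappa^2z_0^3z_1+yz_2,\\
v_3&=z_2\big[(1+y^3z_1)^2(1+\kappa^2y^3z_1)+\varepsilon\kappa^2y^7z_2\big],& v_3'&=z_2\big[\varepsilon z_2+y^2(z_1+z_0^3)^2(z_1+\kappa^2z_0^3)\big].
\end{aligned}$$

For $p=n=2$ this is Rezk's formula [R1]. Zhu [Z] found a different polynomial formula at height two for all primes. We need formulas that are homogeneous and contain no negative power of $z_{n-1}$.

Section 3 proves nonexistence. Section 4 proves Theorem B, and Sections 5 and 6 deduce existence.

## 2. Power operations

An element of homotopical degree $2(p-1)w$ has *weight* $w$. Thus $v_i$ has weight $q_i=(p^i-1)/(p-1)$. Power series rings and completions over graded rings are taken in the graded sense.

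Let $R$ be a $p$-local $H_\infty$ ring with a complex orientation $x$ and formal group law $F$. The orientation need not be $H_\infty$. Assume that $A=\pi_*R$ is even and torsion-free, and that $v_1$ is not a zero divisor on $A/p$. Put $\langle p\rangle(x)=[p](x)/x$ and
$$D(A)=R^*(BC_p)/\mathrm{tr}=A[[\alpha]]/\langle p\rangle(\alpha).$$
This ring is torsion-free, and its associated graded for the powers of $\alpha$ is $(A/p)[\alpha]$.

We use the following standard facts [BMMS, Ch. VIII; AHS, §3]. The extended power and the Thom isomorphism give a natural ring homomorphism
$$\psi:R^{2*}(X)\to R^{2p*}(X\times BC_p)/\mathrm{tr},$$
congruent to the $p$th power modulo $\alpha$. The series $f=\psi(x)$ is a homomorphism $F\to\psi_*F$ over $D(A)$, and
$$f(\alpha)=0,\qquad f(x)\equiv x^p \pmod\alpha,\qquad f(x)=\chi x+\cdots,\quad\text{where }\chi=\prod_{i=1}^{p-1}[i](\alpha).\tag{2.1}$$

For $a\in A_{2m}$ put $\varphi(a)=\chi^m\psi(a)$. This defines a degree-preserving ring map $A\to D(A)[1/p]$. For $m\ge0$ it is the degree-zero power operation on $\widetilde R^0(S^{2m})$, so it does not depend on the orientation. Since $f$ is a homomorphism,
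$$f(x)/\chi=(\varphi\exp_F)(\log_Fx).\tag{2.2}$$

## 3. Nonexistence

Suppose that $R=BP\langle n\rangle^\wedge_p$ is an $H_\infty$ ring, with $3\le n\le\infty$. It is even, so we may choose a ring map $BP\to R$. In cohomology this is the standard surjection of cyclic modules over the Steenrod algebra. Comparing the collapsing Adams spectral sequences gives $A=\pi_*R=\mathbb Z_p[v_1,\dots,v_n]$. In this section the $v_i$ are the Araki generators, so $[p](x)=\sum^F_{i\ge0}v_ix^{p^i}$ with $v_0=p$.

### 3.1. Factoring the $p$-series twice

Write $D=D(A)$ and $F'=\psi_*F$. As a homomorphism of $p$-typical laws, $f$ has the form
$$f=\sum\nolimits^{F'}c_jx^{p^j}.$$
Here $c_j$ has weight $q_j-1$, and $c_1\equiv1\pmod\alpha$. Multiply $\psi$ by $c_1^{-m}$ on $R^{2m}(-)$. It remains a natural ring homomorphism, and (2.1) and (2.2) hold with the same $\varphi$ and with $\chi$ replaced by $s=\chi/c_1$. So we may assume that $c_0=s$ and $c_1=1$.

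The zeros of $f$ are the $[i](\alpha)$. A homomorphism vanishing on the kernel of an isogeny factors through it [Lu]. Hence
$$[p]_F=g\circ f,\qquad g=\sum\nolimits^Fz_ix^{p^i},\qquad z_i\equiv v_{i+1}\pmod\alpha.$$
Consequently, *every element of $D$ of integral weight is a power series with integer coefficients in $s,z_0,\dots,z_{n-1}$.*

Put
$$T=D[[\beta]]\big/\big(g(f(\beta))/f(\beta)\big).$$
The constant terms of the two relations defining $T$ as a quotient of $A[[\alpha,\beta]]$ form a regular sequence generating $(p,v_1)$. So for the $(\alpha,\beta)$-adic filtration,
$$\operatorname{gr}T=\mathbb F_p[v_2,\dots,v_n][\alpha,\beta].$$
In particular, $T$ is a domain.

The surjection from $R^*(BC_p^2)=A[[\alpha,\beta]]/([p](\alpha),[p](\beta))$ to $T$ becomes an isomorphism when the Euler classes of the nontrivial characters are inverted. These classes are nonzero in $T$. Thus $T$ is the image of $R^*(BC_p^2)$ in that localization, and $GL_2(\mathbb F_p)$ acts on $T$.

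Apply $\psi$ to the space $BC_p$. It sends the coordinate to $f(\beta)$ and the transfer to $\langle p\rangle_{F'}(f(\beta))$. The latter vanishes in $T$, because $[p]_{F'}=f\circ g$. So $\psi$ extends to a continuous ring map $D\to T$, which we denote by a prime. Put $t=s'$.

The isogeny $f':F'\to F''$ has kernel generated by $f(\beta)$, and $g(f(\beta))=0$. Hence
$$g=h\circ f',\qquad h=\sum\nolimits^Fw_ix^{p^i},\qquad w_i\equiv v_{i+2}\pmod{(\alpha,\beta)}.$$
In particular $p=w_0st\ne0$ in $T$. Cancelling isogenies on the right gives
$$g'=f\circ h,\qquad [p]_{F''}=f'\circ f\circ h.\tag{3.1}$$
Define $d_i$ by
$$f'\circ f=\sum\nolimits^{F''}_{j,k}c_j'c_k^{p^j}x^{p^{j+k}}=\sum\nolimits^{F''}_id_ix^{p^i}.\tag{3.2}$$
Then $d_0=st$, $d_1=t+s^p$, and $d_2\equiv1\pmod{(\alpha,\beta)}$. The weights of $s,t,w_i,d_3$ are $-1,-p,q_{i+2},p^2$.

The following consequence of the Adem relations is all that we need.

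**Lemma 3.1.** *The element $d_3/d_2$ is a power series with integer coefficients in*
$$a=d_0/d_2,\qquad b=d_1/d_2,\qquad W_i=w_id_2^{p^i}\quad(0\le i\le n-2).$$

*Proof.* For $r\in A_{2m}=\widetilde R^0(S^{2m})$, the iterated degree-zero operation is $\varphi^2(r)=(st)^mr''$. By the $H_\infty$ axioms, it is restricted from $B\Sigma_{p^2}$ along the regular representation of $C_p^2$. Every automorphism of $C_p^2$ is induced by conjugation in $\Sigma_{p^2}$. So $\varphi^2(r)$ is $GL_2(\mathbb F_p)$-invariant.

Write $\log_Fx=\sum\ell_ix^{p^i}$. Taking logarithms of $f'\circ f$ and of $h$ gives
$$\ell_m=\sum_{i+j=m}\varphi^2(\ell_i)(d_j/d_0)^{p^i},\qquad p\,\varphi^2(\ell_m)=\sum_{i+j=m}\ell_i\,(w_jd_0^{p^j})^{p^i}.$$
By induction, all $d_j/d_0$ and $w_jd_0^{p^j}$ are invariant. Hence so are $a$, $b$, $W_i$ and $d_3/d_2$.

The leading forms of $s$ and $t$ are $-\alpha^{p-1}$ and $-(\beta^p-\alpha^{p-1}\beta)^{p-1}$. So the leading forms of $a$ and $b$ are, up to sign, Dickson's generators of $\mathbb F_p[\alpha,\beta]^{GL_2}$. Together with the leading forms of the $W_i$, they generate $(\operatorname{gr}T)^{GL_2}$. Subtracting leading terms successively proves the lemma. ∎

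To evaluate (3.2) we use the addition formula for a $p$-typical law $G$:
$$\sum\nolimits^G_ja_jx=\Big(\sum a_j\Big)x+_G\sum\nolimits^G_{i\ge1}r_ix^{p^i}.\tag{3.3}$$
Here $r_i$ is a universal polynomial of weight $q_i$ in the $v$'s. Put $\gamma(a_1,a_2,\dots)=(\sum a_j^p-(\sum a_j)^p)/p$. Taking logarithms gives
$$r_1\equiv v_1\gamma\pmod p,\qquad r_2\equiv v_2\gamma^p\pmod{(p,v_1)}.$$

We work in quotients of $T/(w_0)=\mathbb F_p[w_1,\dots,w_{n-2}][[\alpha,\beta]]$ of the form $\mathbb F_p[w]/(w^k)[[\alpha,\beta]]$. In such a ring the monomials $s^it^jw^l$ with $l<k$ are linearly independent, and elements of positive weight are divisible by $w$.

### 3.2. The case $p$ odd, $n\ge3$

Put $w=w_1$, and kill $w^3,w_2,\dots,w_{n-2}$. Everything of weight greater than $2q_3$ now vanishes, so $h=wx^p$. From $g=h\circ f'$ and (3.1),
$$z_1=t^pw,\qquad z_2=w,\qquad z_1'=sw,\qquad v_1''=stw,$$
and all other $z_i,z_i',v_i''$ vanish.

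Thus $c_2$ and $c_3$ are polynomials in $s,t^p,w$ divisible by $w$, and $c_2^p=0$. The elements $c_2'$ and $c_3'$ are polynomials in $t$ and $sw$. By weight, $c_3'=0$ and $c_2'$ is a linear combination of $stw$ and $s^2t^{p+2}w^2$.

Now apply (3.3) to (3.2). For multiples $a_j$ of $w$ we have $\gamma(1,a_1,a_2,\dots)\equiv-\sum a_j\pmod{w^2}$. Therefore
$$\begin{aligned}
d_2&=1+tc_2+s^{p^2}c_2'+stw\,\gamma(t,s^p),\\
d_3&=tc_3+c_2'-stw\,(d_2-1)\\
&=tc_3+c_2'-stw\,(tc_2+s^{p^2}c_2')-s^2t^2w^2\gamma(t,s^p).
\end{aligned}$$
Outside the last term, every exponent of $t$ is congruent to $1$ or $2$ modulo $p$. The last term contains $s^{p^2-p+2}t^3w^2$ with coefficient $1$. So this monomial occurs in $d_3$.

On the other hand, $W_1=wd_2^p=w$. The only nonzero monomials of weight $p^2$ in $a,b,w$ are $aw$ and $a^2b^pw^2$. By Lemma 3.1, $d_3$ is a linear combination of
$$stw\qquad\text{and}\qquad s^2t^2(t^p+s^{p^2})w^2.$$
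Neither contains a monomial with $t$-exponent $3$. This is a contradiction.

### 3.3. The case $p=2$, $n\ge4$

Put $w=w_2$, of weight $15$, and kill $w_1,w^2,w_3,\dots,w_{n-2}$. Now $h=wx^4$, so
$$z_2=t^4w,\qquad z_3=w,\qquad z_2'=sw,\qquad v_2''=stw,$$
and all other $z_i,z_i',v_i''$ vanish. Equations (3.2) and (3.3) give
$$d_3=tc_3+c_2'+s^8c_3'+s^5t^3w.$$
By weight, the first three terms lie in the span of $st^5w$ and $s^9tw$. By Lemma 3.1, $d_3$ is a linear combination of
$$ab^4w=(st^5+s^9t)w\qquad\text{and}\qquad a^3bw=(s^3t^4+s^5t^3)w.$$
This is impossible, since $d_3$ contains $s^5t^3w$ but not $s^3t^4w$.

We have proved (2)⇒(3) in Theorem A. The obstruction in §3.3 involves $v_4$, as do those of Lawson and Senger. The one in §3.2 involves $v_3^2$.

## 4. Proof of Theorem B

From now on $(p,n,\kappa)$ is as in Theorem B.

### 4.1. Chains of isogenies

Let $O$ be the Lubin–Tate deformation ring of $\Gamma$ over $\mathbb Z_p$, with universal deformation $G$. Let $P$ classify subgroups of $G$ of order $p$, and let $B$ classify full flags of subgroups of $G[p]$. These are local rings, finite over $O$ [St1]. Equivalently, $B$ classifies chains
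$$G=G_0\xrightarrow{f_1}G_1\to\cdots\xrightarrow{f_n}G_n=G_0$$
of deformations of $\Gamma$, in which each $f_i$ lifts $x^p$ and the composite is $[\kappa]$.

Rotating the chain defines an automorphism $\sigma$ of $B$ with $\sigma^n=1$, $G_i=\sigma^iG$ and $\sigma O\subset P$. Choose a coordinate $x$ on $G$ equivariant for the automorphisms $x\mapsto\zeta x$ of $\Gamma$, where $\zeta^{p^n-1}=1$. Put $e=dx$, and let $y_i=\sigma^{i-1}y_1$ be the linear coefficient of $f_i$.

These automorphisms grade $O$, $P$ and $B$ by $\mathbb Z/q_n$, with $\deg y_i=-p^{i-1}$. We have
$$\widehat A:=\pi_*\widehat E=\bigoplus_{w\in\mathbb Z}O_w\,e^{(p-1)w},\qquad \mathcal D:=\widehat E^*(B\Sigma_p)/\mathrm{tr}=\bigoplus_{w\in\mathbb Z}P_w\,e^{(p-1)w}.$$
The second identification is Strickland's theorem [St2]. The ring $\mathcal D$ is the part of $D(\widehat A)$ of integral weight. By [AHS], the degree-zero power operation is given by the universal isogeny $f_1$. Thus
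$$\varphi|_O=\sigma,\qquad\varphi(e)=y_1e.$$

Put $H=O$ if $n=2$ and $H=P$ if $n=3$. In both cases $f_n\circ f_{n-1}$ is defined over $H$. Let $b\in H$ be its coefficient of $x^p$. Orders and leading forms will refer to the maximal ideal of $B$, and subrings carry the induced filtration.

**Lemma 4.1.**

(a) *Modulo $y_1$ we have $f_1(x)\equiv x^p$, and $\sigma u\equiv u^p$ for $u\in O$.*

(b) *$B=\mathbb Z_p[[y_1,\dots,y_n]]/(y_1\cdots y_n-\kappa)$, so $\operatorname{gr}B=\mathbb F_p[y_1,\dots,y_n]$. Moreover*
$$b\equiv y_n+y_{n-1}^p\pmod{y_{n-1}y_n}.\tag{4.1}$$

(c) *$\operatorname{gr}O$ is spanned by the monomials $y_1^{i_1}\cdots y_n^{i_n}$ with $i_1\le\dots\le i_n$, and $\operatorname{gr}H$ by those with $i_{n-1}\le i_n$.*

(d) *If $n=3$, then $O=P\cap\sigma^{-1}P$. No leading form of an element of $P+\sigma^{-1}P$ contains a monomial with $i_1>i_2>i_3$.*

*Proof.* The product of the $y_i$ is $\kappa$. Modulo $y_i$ we are therefore in characteristic $p$, and $f_i$ is Frobenius followed by an isomorphism of deformations. Universality of $G$ gives (a).

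Modulo all the $y_i$, the classifying map of $G$ is fixed by the $n$th power of Frobenius. So the deformation and the flag are trivial, and the $y_i$ generate the maximal ideal of $B$. Flags exist over the geometric generic point of $O$, so $\dim B=n$. Hence the surjection to $B$ from the regular ring in (b) is an isomorphism. Part (a) gives (4.1) modulo each of the coprime elements $y_{n-1}$ and $y_n$.

If $n=2$, then $\kappa,b$ are regular parameters of $O$, with leading forms $y_1y_2,y_2$.

If $n=3$, then $y_1,y_2y_3,b$ generate the maximal ideal of $P$. Indeed, modulo these elements $f_3\circ f_2$ factors through the square of Frobenius, and the preceding argument applies. Their leading forms are $y_1,y_2y_3,y_3$. The coefficients of $x,x^2,x^4$ in $[\kappa]=(f_3\circ f_2)\circ f_1$ are regular parameters of $O$, with leading forms $y_1y_2y_3,y_2y_3,y_3$.

In each case the leading forms are algebraically independent, which proves (c).

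Finally, $\operatorname{gr}\sigma^{-1}P$ is spanned by the monomials with $i_1\le i_2$, so $\operatorname{gr}P\cap\operatorname{gr}\sigma^{-1}P=\operatorname{gr}O$. Any cancellation of leading forms between $P$ and $\sigma^{-1}P$ can thus be removed by subtracting an element of $O$. This proves (d). ∎

We will use the following *rescaling rule*. Suppose that a unit $\lambda\in B$ satisfies $\sigma\lambda\equiv\lambda^p\pmod{y_1}$. Then the substitutions
$$y_i\mapsto y_i\,\frac{\sigma^i\lambda}{\sigma^{i-1}\lambda},\qquad b\mapsto b\,\frac{\lambda}{(\sigma^{n-2}\lambda)^p}\tag{4.2}$$
preserve the relation $\prod y_i=\kappa$ and the congruence (4.1). The latter is checked separately modulo $y_{n-1}$ and $y_n$. For $\lambda\in O$, the first substitution is the effect of replacing $e$ by $\lambda e$.

Our aim is to make $b$ equal to a prescribed series $\theta(y_1,\dots,y_n)$. For $n=2$ we take $\theta=y_2+y_1^p$. For $n=3$ we construct $\theta$ next.

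### 4.2. The exceptional model

Let $(p,n)=(2,3)$. The equation for $\kappa$ implies
$$\kappa+2=\kappa^2(1+2\kappa).\tag{4.3}$$
In $\mathbb Q_2[X,Y,Z]$, put $U=Y+Z$, $V=X+Y$ and
$$\begin{aligned}
M&=\kappa^2X+Y+\kappa^3Z,\qquad N=X+\kappa^3Y+\kappa Z,\\
Q&=X^2+\kappa^2Y^2+\kappa^4Z^2+2\kappa XY+2\kappa^3YZ+(\kappa+\kappa^3)XZ.
\end{aligned}$$
Comparing coefficients, using only (4.3), gives three identities of cubic forms:
$$\begin{aligned}
C:=X^2U+\kappa^3XU^2+YZM&=ZV^2+\kappa^3Z^2V+XYN,\\
NQ&=(X+\kappa U)^2(X+\kappa^3U)+\varepsilon\kappa^3\,YZM,\\
MQ&=\kappa^2(V+\kappa Z)^2(V+\kappa^3Z)+\varepsilon\,XYN.
\end{aligned}\tag{4.4}$$
These were suggested by the reducible polynomials $g(y)-h(z)$ of degree seven over $\mathbb Q(\sqrt{-7})=\mathbb Q(\kappa)$; see [CC].

Let $\Phi$ be the substitution $X\mapsto Y\mapsto Z\mapsto\kappa X$. Note that $\Phi(V)=U$ and $\Phi(XYN)=YZM$. Define
$$\begin{gathered}
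v_1=\kappa(X+Y+Z),\qquad v_2=\kappa C,\qquad v_3=\kappa\,XYZ\,MNQ,\\
y=1/X,\qquad z_0=\kappa X,\qquad z_1=\kappa X^2U,\qquad z_2=\kappa X^4\,YZM,
\end{gathered}$$
and $v_i'=\Phi(v_i)/y^{q_i}$. These elements satisfy the six formulas of Theorem B. For $v_2$ and $v_3$, use the expressions in (4.4) that involve $U$. For $v_2'$ and $v_3'$, apply $\Phi$ to those that involve $V$.

Let $B^\circ=\mathbb Z_2[[s_1,s_2,s_3]]/(s_1s_2s_3-\kappa)$, with $\sigma s_i=s_{i+1}$ cyclically and $\deg s_i=-2^{i-1}\in\mathbb Z/7$. Substitute
$$X=1/s_1,\qquad Y=s_1/s_2,\qquad Z=s_1s_2/s_3.$$
A homogeneous expression $r$ of degree $w$ acquires degree $w$ modulo $7$, and $\Phi(r)$ becomes $s_1^w\sigma(r)$. In particular $v_i'=\sigma v_i$. We find
$$y=s_1,\qquad z_0=s_2s_3,\qquad z_1=s_3+s_2^2,\qquad z_2=1+s_2^3s_3^2+\kappa^2s_1s_2^3.$$
So $v_1,v_2,v_3$ lie in $B^\circ$ and have leading forms $s_2s_3,s_3,1$.

Put $\lambda=v_3^{1/7}$, and $\bar r=r/\lambda^w$ for $r$ of degree $w$. Let $P^\circ$ be the closed subring generated by $\bar y,\bar z_0,\bar z_1$. Hensel's lemma, applied to the equation $\bar v_3=1$, shows that $\bar z_2\in1+\bar yP^\circ$. The formula for $v_3'$ then gives
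$$c:=\sigma\lambda/\lambda^2=(v_3'/v_3^2)^{1/7}\in1+\bar yP^\circ.$$

Apply the rescaling rule to $s_i$ and $z_1$. It produces parameters $y_1=c\bar y$, $y_2=\sigma y_1$, $y_3=\sigma^2y_1$ with product $\kappa$, and the element
$$\theta=\bar z_1/c^2\equiv y_3+y_2^2\pmod{y_2y_3}.$$
We regard $\theta$ as a series in the $y_i$.

The ring $P^\circ$ has regular parameters $y_1,y_2y_3,\theta$. It contains both $\bar v_i$ and $\sigma\bar v_i=\overline{v_i'}/c^{q_i}$. So for $i=1,2$ there are power series $J_i,K_i$ with coefficients in $\{0,1\}$ such that
$$\bar v_i=J_i(y_1,y_2y_3,\theta)=K_i(y_3,y_1y_2,\sigma^{-1}\theta).\tag{4.5}$$
Give the three arguments $T_1,T_2,T_3$ the orders $1,2,1$. The leading forms of $\bar v_1$ and $\bar v_2$ show that, up to terms of higher order,
$$J_1=T_2,\qquad K_1=T_1T_3,\qquad J_2=T_3,\qquad K_2=T_1.\tag{4.6}$$

### 4.3. Successive approximation

Return to $B$, with $n=2$ or $3$. A *frame* is a pair $(e,b)$ of the following kind. The element $e$ is the original $e$ times a unit of $O_0$ with residue $1$; it determines the $y_i$ through $\varphi(e)=y_1e$. The element $b\in H$ is homogeneous and satisfies (4.1).

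**Proposition 4.2.** *There is a frame with $b=\theta(y_1,\dots,y_n)$.*

*Proof.* For any frame, the error $\delta=b-\theta(y_1,\dots,y_n)$ is homogeneous and divisible by $y_{n-1}y_n$. Let $r\ge2$ be its order. We use two moves to raise $r$.

*Move 1.* Add to $b$ a homogeneous element of $y_{n-1}y_nH$ of order $r$. By Lemma 4.1(c), this can remove from the leading form of $\delta$ any monomial with $i_{n-1}\le i_n$.

*Move 2.* Rescale by $\lambda=1+m$, where $m\in O_0$ has order $r-1$. Modulo terms of order $r+1$, this changes $b$ by $y_nm$ and $\theta$ by $y_n(m-\sigma^{-1}m)$. So it changes $\delta$ by $y_n\sigma^{-1}m$. By Lemma 4.1(c), it can remove any monomial with
$$1\le i_2\le i_1+1\quad(n=2),\qquad\qquad0\le i_3-1\le i_1\le i_2\quad(n=3).$$
The required $m$ does have degree zero, because $\deg\delta=\deg y_n$.

For $n=2$ these moves remove all monomials. For $n=3$ they leave only those with
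$$i_1>i_2>i_3\qquad\text{or}\qquad i_2>i_3>i_1+1.$$
We claim that these do not occur. Consider
$$J_i(y_1,y_2y_3,b)-K_i(y_3,y_1y_2,\sigma^{-1}b)\in P+\sigma^{-1}P.$$
By (4.5), this expression vanishes when $b$ is replaced by $\theta$. By (4.6), its leading form is therefore that of $\delta$ for $i=2$, and that of $y_3\sigma^{-1}\delta$ for $i=1$. The operator $y_3\sigma^{-1}$ sends exponents $(i_1,i_2,i_3)$ to $(i_2,i_3,i_1+1)$. Lemma 4.1(d) now excludes both families.

So $r$ can always be raised. The orders of the corrections tend to infinity, and the frames converge. ∎

*Proof of Theorem B.* Use this frame. For $n=2$ put
$$v_1=be^{p-1},\qquad v_2=z_1=e^{p^2-1},\qquad y=y_1e^{1-p},\qquad z_0=y_2e^{p-1}.$$
The formulas follow from $b=y_2+y_1^p$ and $\sigma b=y_1+y_2^p$.

For $n=3$, the $y_i$ identify $B$ with $B^\circ$, compatibly with $\sigma$ and the grading. Since $b=\theta$, we have $P=P^\circ$. By Lemma 4.1(d), $\bar v_1$ and $\bar v_2$ lie in $O$, and their leading forms show that $O=\mathbb Z_2[[\bar v_1,\bar v_2]]$. Send an expression $r$ of degree $w$ to $\bar re^w$. This sends $v_3$ to $e^7$ and $\Phi$ to $\varphi$, so it gives the required presentations. ∎

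In both cases $y\equiv y_1e^{1-p}\pmod{y^2}$.

## 5. Descending the formal group

Let $A=\mathbb Z_p[v_1,\dots,v_n]\subset\widehat A$, with the generators of Theorem B.

**Proposition 5.1.** *There is a $p$-typical orientation of $\widehat E$ whose formal group law is defined over $A$. For this orientation, $\varphi(A)\subset D(A)$.*

*Proof.* Put
$$\mathcal D_A=\mathbb Z_p[z_0,\dots,z_{n-1}][[y]]/(yz_0-\kappa)\subset\mathcal D.$$
This is an additive direct summand, with complement given by the negative powers of $z_{n-1}$. Hence $\mathcal D_A[1/p]\cap\mathcal D=\mathcal D_A$. By Theorem B, $\mathcal D_A$ contains $A$ and $\varphi(A)$, and
$$\mathcal D_A/y=A/p\ \subset\ \widehat A/p=\mathcal D/y.$$

Take any $p$-typical orientation. Let $\ell_m$ be the coefficients of its logarithm and $V_m$ its Hazewinkel generators. By (2.2) and Lemma 4.1(a), the series $\tilde f=(\varphi\exp)\circ\log$ satisfies
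$$y\tilde f\in\mathcal D[[x]],\qquad y\tilde f\equiv x^p\pmod y.$$

Suppose that $V_1,\dots,V_{m-1}\in A$. Let $r$ be the coefficient of $x^{p^m}$ in $\tilde f$. Then $pr\in p\mathcal D$ if $m>1$, and $pr\in p/y+p\mathcal D$ if $m=1$. Modulo $\mathcal D_A[1/p]$ we have $r\equiv\ell_m-\varphi(\ell_m)$, and $p\ell_m-V_m\in A[1/p]$. Therefore
$$V_m-\varphi(V_m)-pr\in\mathcal D_A[1/p]\cap\mathcal D=\mathcal D_A.$$
Since $\varphi(V_m)\in y\mathcal D$, reduction modulo $y$ gives $V_m\in A+p\widehat A$.

A change of $p$-typical orientation beginning in degree $p^m$ can alter $V_m$ by any multiple of $p$, and it fixes the earlier $V_i$. So we can arrange that $V_m\in A$. These changes converge as $m\to\infty$, which proves the first assertion.

Now $y\tilde f$ has coefficients in $\mathcal D_A[1/p]\cap\mathcal D=\mathcal D_A$, and it vanishes at $\alpha$. Dividing by $\alpha$ gives an equation $y+u\alpha^{p-1}+\dots=0$ over $\mathcal D_A$, with $u$ a unit. Solving it gives $\alpha^{p-1}\in y\mathcal D_A^\times$. Since $\mathcal D_A/y=A/p$, every element of $\mathcal D_A$ is a power series in $\alpha^{p-1}$ over $A$. Thus $\varphi(A)\subset\mathcal D_A\subset D(A)$. ∎

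## 6. Realization

We follow the chromatic gluing strategy of [LN]. The case $n=3$ needs an additional $K(2)$-local step, so we treat heights one and two together. Fix the $BP_*$-algebra structure on $A$ and the map $\varphi:A\to D(A)$ of Proposition 5.1.

### 6.1. Local realization

Let $1\le h<n$, so that $h\le2$, and let $I=(p,\dots,v_{h-1})$. For a $BP_*$-algebra $C$, write $C_{K(h)}=(v_h^{-1}C)^\wedge_I$. For an even Landweber exact ring spectrum, this operation computes the homotopy of the $K(h)$-localization.

An *$A$-ring of height $h$* is a $K(h)$-local $E_\infty$ ring $S$ with a $p$-typical orientation and a $BP_*$-algebra map $A\to\pi_*S$ commuting with $\varphi$. We require that $\pi_*S$ be even and equal to $(\pi_*S)_{K(h)}$, and that $p,\dots,v_{h-1}$ be a regular sequence on it. An example is $L_{K(h)}\widehat E$.

**Proposition 6.1.** *There is an $A$-ring $R_h$ of height $h$ with $\pi_*R_h=A_{K(h)}$. For every $A$-ring $S$ of height $h$, the map $A_{K(h)}\to\pi_*S$ is induced by an $E_\infty$ map $R_h\to S$. If $h=1$, this map is unique up to homotopy.*

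Let $E$ be Morava $E$-theory of height $h$. Take tensor products of spectra $K(h)$-locally, and put $E^k=E^{\otimes(k+1)}$. We use four known results.

**(i) Operations** [R2, R3]. The homotopy of a $K(h)$-local commutative $E$-algebra is an algebra over Rezk's monad $\mathbb T$. On an even torsion-free algebra, a $\mathbb T$-structure is equivalent to an action of the additive operations satisfying the Frobenius congruence. The additive operations are generated by the components of $\varphi$ in degree zero. So a $p$-saturated subalgebra stable under these components is a sub-$\mathbb T$-algebra, and an $E_*$-algebra map between such algebras that commutes with $\varphi$ is a $\mathbb T$-map.

**(ii) Koszulity** [R3; B2, §6]. Quillen cohomology of $\mathbb T$-algebras is Ext from the cotangent complex, over the algebra $\Delta$ of operations on indecomposables extended to the coefficient ring. With complete coefficients, it is unchanged by completion. The algebra $\Delta$ is Koszul. Its Koszul modules $K_r$ are finite free over $E_0$ and vanish for $r>h$.

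**(iii) Obstruction theory** [B1, §5]. For a loop theory, the obstructions to realizing a discrete model $\Lambda$ lie in quotients of the Quillen cohomology groups $H^{t+2}(\Lambda;\Omega^t\Lambda)$, $t\ge1$. The space of maps realizing a given map $\Lambda\to C$ is the limit of a tower. At stage $t\ge1$ the obstruction lies in $H^{t+1}(\Lambda;\Omega^tC)$, and the nonempty fibers have $\pi_i=H^{t-i}(\Lambda;\Omega^tC)$.

**(iv) Descent** [M, §10]. The category of $K(h)$-local spectra is the symmetric monoidal limit of the categories of $K(h)$-local $E^k$-modules.

*Proof of Proposition 6.1.* Let $\Lambda=A_{K(h)}$, and let $C$ be either $\Lambda$ or the homotopy of an $A$-ring $S$. Put
$$C^k=(\pi_*E^k\otimes_{BP_*}BP_*BP\otimes_{BP_*}C)^\wedge_I.$$
If $C=\pi_*S$, then $C^k=\pi_*(E^k\otimes S)$. The scheme of isomorphisms between formal groups of height $h$ is a pro-étale cover. So $C^\bullet/I^j$ is the Amitsur complex of the faithfully flat map $C/I^j\to C^0/I^j$.

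*Step 1: the $\mathbb T$-structure.* First take $S=L_{K(h)}\widehat E$. The map $\Lambda^0\to C^0$ is injective modulo $I$. By regularity and completeness it is injective modulo $p$, so $\Lambda^0$ is a closed $p$-saturated subalgebra.

Its dense subring $E_*BP\otimes_{BP_*}A$ is generated rationally by $E_*$ and $A$. The map $\varphi$ sends both into $D(\Lambda^0)[1/p]$. Also $D(C^0)=C^0\otimes_{E_*}D(E_*)$ with $D(E_*)$ finite free, and likewise for $\Lambda^0$. Saturation and continuity now show that $\varphi$ sends the degree-zero part of $\Lambda^0$ into $D(\Lambda^0)$.

By (i), $\Lambda^0$ is a sub-$\mathbb T$-algebra. By base change, $\Lambda^\bullet\subset C^\bullet$ is a cosimplicial subalgebra closed under all power operations over $E^\bullet$. For any other $A$-ring, the same density argument shows that $\Lambda^\bullet\to C^\bullet$ preserves these operations.

*Step 2: the obstruction groups.* Consider cosimplicial $K(h)$-local commutative $E^\bullet$-algebras. They are monadic over the product of the categories of $K(h)$-local $E^k$-modules, and the monad preserves geometric realizations. Thus (iii) applies to the theory of diagrams freely generated by homotopy classes in any cosimplicial degrees [B1, §§3, 6]. These diagrams are levelwise free. The discrete models are the cosimplicial complete algebras with power operations under $\pi_*E^\bullet$.

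Let $\mathcal K^k(t)$ be the Quillen cochain complex of $\Lambda^k$ relative to $\pi_*E^k$, with coefficients in $\Omega^tC^k$. Every structure map of $\Lambda^\bullet$ is a derived completed base change. So the Quillen cochain complex of the diagram is $\operatorname{Tot}\mathcal K^\bullet(t)$.

The ring $\Lambda^0/I$ is ind-étale over $(E_*/I)[v_{h+1},\dots,v_n]$. Hence the completed cotangent complex $L^k$ of $\Lambda^k$ over $\pi_*E^k$ is a finite free module on even generators. The operations in $\Delta$ preserve parity, so $\mathcal K^k(t)=0$ for odd $t$.

For even $t$, filter the cobar complex by the total arity $p^r$ of the operations. Arity is intrinsic to free algebras, so this filtration is compatible with the cosimplicial maps. By (ii), only the pieces with $0\le r\le h$ are nonzero. The $r$th piece is concentrated in cohomological degree $r$, where it is the degree-zero part of
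$$\operatorname{Hom}_{C^k}\big((C^k\otimes_{E_0}K_r)\otimes_{\Lambda^k}L^k,\ \Omega^tC^k\big).$$
These are finite projective $C^k$-modules, and they commute with base change along every cosimplicial map. Apply faithfully flat descent modulo each $I^j$, and pass to the limit of the resulting surjective tower. It follows that these cosimplicial modules have no higher cohomology. Therefore
$$H^i(\Lambda^\bullet;\Omega^tC^\bullet)=0\qquad\text{if $t$ is odd or }i>h.\tag{6.1}$$

*Step 3: realization.* Since $h\le2$, (6.1) kills $H^{t+2}$ and $H^{t+1}$ for all $t\ge1$. By (iii), the diagram $\Lambda^\bullet$ and all the maps $\Lambda^\bullet\to\pi_*(E^\bullet\otimes S)$ are realized. The realizing diagram is compatible with base change, as one sees on homotopy groups. By (iv), it comes from an $E_\infty$ ring $R_h$, and the maps come from maps $R_h\to S$. The descent spectral sequence gives $\pi_*R_h=\Lambda$.

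Choose any orientation of the even ring $R_h$. In $L_{K(h)}\widehat E$, it differs from the given orientation by a strict isomorphism between two laws defined over $\Lambda$. This isomorphism has coefficients in $\Lambda[1/p]$, hence in $\Lambda$ by saturation. So the given orientation lifts to $R_h$. Compatibility with $\varphi$ can be checked in $L_{K(h)}\widehat E$. Thus $R_h$ is an $A$-ring.

Finally, let $h=1$. A map $R_1\to S$ inducing the given map on homotopy preserves orientations, because a law over a torsion-free ring has no nontrivial strict automorphism. So it induces the given map $\Lambda^\bullet\to C^\bullet$. By (6.1), all fibers in the tower of (iii) are connected, and their connectivity tends to infinity. The limit is therefore connected. ∎

### 6.2. Proof of Theorem A

We have proved (2)⇒(3). The implication (1)⇒(2) follows by $p$-completion and [AL]. It remains to construct $E_\infty$ forms in the two cases of Theorem B. Write $L_h$ for $L_{K(h)}$.

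For $n=2$, put
$$R'=R_1\times_{L_1\widehat E}\widehat E.$$
For $n=3$, first put $S=R_2\times_{L_2\widehat E}\widehat E$. Proposition 6.1 gives maps from $R_1$ to $L_1R_2$ and to $L_1\widehat E$, and a homotopy between their composites to $L_1L_2\widehat E$. These define a map $R_1\to L_1S$. Put
$$R'=R_1\times_{L_1S}S.$$

In either case, $R'$ is the limit of a punctured $n$-cube of $E_\infty$ rings. The vertex indexed by $J=\{j_1<\dots<j_r\}$ has homotopy
$$A_J=(\cdots(A_{K(j_r)})\cdots)_{K(j_1)}.$$
Add the vertex $A_\varnothing=A$, and let $N$ be the total fiber of this cube in the derived category of graded $A$-modules.

Reduce modulo $p,\dots,v_{h-1}$ and invert $v_h$. The vertices with $\min J<h$ vanish, and the remaining edges in direction $h$ become isomorphisms. This holds for each $1\le h\le n$, so $N/p$ is $(v_1,\dots,v_n)$-torsion.

For nonempty $J$, some $v_j$ is invertible on $A_J$, so $A_J/p$ has no local cohomology at $(v_1,\dots,v_n)$. Hence
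$$N/p\simeq\big(A/(p,v_1^\infty,\dots,v_n^\infty)\big)[-n].$$
This is concentrated in negative internal degrees. So is $N$, since it is $p$-complete in each degree. The spectral sequence of the finite limit now gives $\pi_*\tau_{\ge0}R'=A$.

Let $\mathbb Q[v_1,\dots,v_n]$ denote the free rational $E_\infty$ ring on these even generators. Form the pullback of $E_\infty$ rings
$$R=\tau_{\ge0}R'\times_{(\tau_{\ge0}R')[1/p]}\mathbb Q[v_1,\dots,v_n].$$
Then $\pi_*R=\mathbb Z_{(p)}[v_1,\dots,v_n]$, and the map $R\to\widehat E$ induces the inclusion into $\widehat A$.

Choose a ring map $BP\to R$, and let $V_i$ be the images of the Hazewinkel generators. By weight, for $i\le n$ we have $V_i=u_iv_i$ plus a polynomial in $v_1,\dots,v_{i-1}$, with $u_i\in\mathbb Z_{(p)}$. The formal group of $\widehat E$ is the universal deformation of $\Gamma$. So $V_n$ is a unit in $\widehat A$, and $p,V_1,\dots,V_{n-1}$ generate its homogeneous maximal ideal. Thus every $u_i$ is a unit, and $R$ is an $E_\infty$ form of $BP\langle n\rangle$. ∎
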